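\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb Z}\nc{\N}{\mathbb N}\nc{\Q}{\mathbb Q}\nc{\R}{\mathbb R}
\nc{\C}{\mathbb C}\nc{\I}{\mathbb I}\nc{\A}{\mathcal A}\nc{\cO}{\mathcal O}
\nc{\cC}{\mathcal C}\nc{\cH}{\mathcal H}\nc{\D}{\mathbb D}
\nc{\U}{\mathbf U}\nc{\Udot}{\dot{\mathbf U}}
\nc{\B}{\mathbf B}\nc{\Bdot}{\dot{\mathbf B}}
\nc{\f}{\mathbf f}\nc{\fA}{{}_{\A}\mathbf f}\nc{\one}{\mathbf 1}
\nc{\fU}{\mathfrak U}\nc{\tU}{\widetilde{\mathfrak U}}
\nc{\sE}{\mathsf E}\nc{\sF}{\mathsf F}\nc{\sG}{\mathsf G}\nc{\sM}{\mathsf M}
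\nc{\sN}{\mathsf N}\nc{\sP}{\mathsf P}\nc{\sX}{\mathsf X}\nc{\sY}{\mathsf Y}
\nc{\bb}{\mathbf b}\nc{\bc}{\mathbf c}\nc{\bi}{\mathbf i}\nc{\bj}{\mathbf j}
\nc{\fus}{\mathbin{\natural_\zeta}}\nc{\dia}{\mathbin{\diamondsuit_\zeta}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[PBW and canonical bases in Kac--Moody type]
{PBW bases and canonical bases for modified quantum groups of Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37}
\keywords{Quantum groups, canonical basis, PBW basis, Kac--Moody 2-category}

\begin{abstract}
We extend Wang's theorem on PBW bases for modified quantum groups from finite
type to all symmetrizable Kac--Moody types. Every convex order yields an
orthogonal PBW basis, along with two companion bases in which the canonical
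basis has a unitriangular expansion. For every symmetric type, we prove that
the canonical basis consists of the classes of the self-dual indecomposable
1-morphisms of the Kac--Moody 2-category, as Webster had shown for type ADE.
It follows that the coefficients of one of these expansions are graded
decomposition numbers. The three bases agree in finite type, and examples show
that they cannot be merged in general.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Udot$ be a modified quantum group with canonical basis $\Bdot$, and let
$\f\cong\U^\pm$ be Lusztig's algebra with canonical basis $\B$ \cite{Lu93}.
Wang \cite{Wa21} found an isometry $\f\otimes\f\to\Udot\one_\zeta$,
$x\otimes y\mapsto x\fus y$. In finite type he applied it to Lusztig's PBW
basis of $\f$. The outcome is an orthogonal PBW basis of $\Udot$ in which
$\Bdot$ has a unitriangular expansion, with positive coefficients in type ADE.
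He noted that orthogonality is lost for the affine PBW basis of \cite{BCP99},
and he asked for a categorical explanation of the positivity.

\subsection{}
In this paper we remove the finite type hypothesis. Orthogonality and
triangularity are treated for all symmetrizable Cartan data. Positivity, with
its categorical explanation, is treated for all symmetric ones. The main
results are Theorems~\ref{thm:indec} and~\ref{thm:main}.

\subsection{}
Outside finite type, the properties of Wang's basis are shared among three
bases of $\Udot$, each attached to an arbitrary convex order.
\begin{itemize}
\item The \emph{PBW basis} comes from ordered monomials in root vectors, with
$\mult\beta$ root vectors for each positive root $\beta$. It is orthogonal.
\item The \emph{standard basis} is block orthogonal. The expansion of $\Bdot$
in it is unitriangular, and is positive in symmetric type.
\item The \emph{orthogonalized standard basis} is orthogonal, and the expansion
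of $\Bdot$ in it is unitriangular.
\end{itemize}
Such a splitting is unavoidable. Already for $\f$ of type $A_2^{(1)}$, no basis
is at once orthogonal, unitriangular and positive
(Proposition~\ref{prop:sharp}).

The underlying bases of $\f$ are built in Section~\ref{sec:f}. We use an
algebraic form of Reineke's Harder--Narasimhan recursion \cite{Re03}, and then
Lyndon words on each ray. PBW bases from Lyndon words are well known
\cite{Kh99,Le04}; their orthogonality was proved for finite root systems in
\cite{An15,CHW16}. The standard basis of $\f$ is modeled on the affine bases of
\cite{BCP99,BN04}. In symmetric type it can also be extracted from the
semicuspidal theory of Tingley and Webster \cite{TW16} together with
\cite{VV11,R12}. Our construction needs no symmetry assumption.

\subsection{}
Now let the Cartan datum be symmetric. The algebra $\Udot$ is categorified by
the Kac--Moody 2-category $\fU$ \cite{KL10,R08}. Khovanov and Lauda asked, for
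$\mathfrak{sl}_n$, whether its indecomposable 1-morphisms give $\Bdot$. This is
a theorem of Lauda \cite{La10} for $\mathfrak{sl}_2$ and of Webster \cite{We15}
for type ADE, and Wang's positivity rests on Webster's work. To our knowledge
the general case has remained open. The closest results are those of Lee
\cite{Lee26}, who showed that the indecomposables have the same crystal as
$\Bdot$, and of Fang and He \cite{FH26a,FH26b}, who proved Lusztig's positivity
conjecture for $\Bdot$ without categorification. The positivity for tensor
products in \cite{FH26a}, combined with Wang's limit argument, also shows that
$\Bdot$ is positive in the fused canonical basis $\{b_1\fus b_2\}$.

In Section~\ref{sec:cat} we prove that the indecomposables give $\Bdot$ in
every symmetric type. We borrow from Fang and He the idea of enlarging the
Cartan datum and exhausting a lowest weight module by Demazure modules. The new
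steps are a degree estimate and a fullness lemma, which make this idea work for
2-morphisms.

We then identify the transition coefficients with multiplicities in proper
standard modules. These modules come from Brundan's theory of graded triangular
bases \cite{Br23}, where the categorification of the fused canonical basis and
of the finite type PBW basis was announced; see also \cite{BWW25}. We include a
proof of the part of this that we need.

\section{An orthogonal decomposition of the half quantum group}
\label{sec:f}

In this section the Cartan datum is arbitrary. We decompose $\f$ according to a
convex order, and construct bases adapted to the decomposition.

\subsection{Quantum groups and Wang's isometry}

We follow \cite{Lu93}, writing $q$ for $v$. The set $\I$ is finite, and the
root datum is $X$-regular and $Y$-regular. Put $\A=\Z[q,q^{-1}]$ and
$\cO=\Z[[q^{-1}]]\cap\Q(q)$. The algebra $\f=\bigoplus_{\nu\in\N\I}\f_\nu$ has
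generators $\theta_i$ and integral form $\fA$. Its coproduct $r$ is defined
over $\A$. It is multiplicative for the product
$(x\otimes x')(y\otimes y')=q^{|x'|\cdot|y|}xy\otimes x'y'$, and
$(xy,z)=(x\otimes y,r(z))$. We write $r_{\nu_1,\dots,\nu_k}$ for the component
of the iterated coproduct in $\f_{\nu_1}\otimes\dots\otimes\f_{\nu_k}$. With
$\Phi^+$ the set of positive roots, \cite[33.1.3]{Lu93} gives
\begin{equation}\label{eq:ch}
\ch\f:=\sum_\nu(\dim\f_\nu)z^\nu
=\prod_{\beta\in\Phi^+}(1-z^\beta)^{-\mult\beta}.
\end{equation}

The bases $\B$ and $\Bdot=\{b_1\dia b_2\}$ are \emph{almost orthonormal}, that
is, $(b,b')\in\delta_{b,b'}+q^{-1}\cO$. An integral bar-invariant element with
norm in $1+q^{-1}\cO$ lies in $\pm\B$, respectively $\pm\Bdot$
\cite[14.2.3, 26.3.1]{Lu93}. By almost orthonormality, the norm $(x,x)$ of a
nonzero element of $\f^{\otimes k}$ has positive leading coefficient. Thus the
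form is \emph{anisotropic}, even over $\Q((q^{-1}))$.

\begin{thm}[{\cite[Proposition 2.5, Theorems 2.8, 2.9]{Wa21}}]\label{thm:wang}
For $\zeta\in X$ there is a linear isometry $\mathcal F_\zeta$ from
$\f\otimes\f$ onto $\Udot\one_\zeta$, written $x\otimes y\mapsto x\fus y$, with
the following properties.
\begin{enumerate}
\item For homogeneous $x,y$, the difference $x\fus y-x^+y^-\one_\zeta$ is a
combination of elements $x_1^+y_1^-\one_\zeta$ with $\hgt|x_1|<\hgt|x|$ and
$\hgt|y_1|<\hgt|y|$.
\item For $\bb=(b_1,b_2)\in\B^2$ we have
$b_1\dia b_2=b_1\fus b_2+\sum P_{\bb',\bb}\,b_1'\fus b_2'$. Here
$P_{\bb',\bb}\in\cO$, and the sum is over $\bb'$ with $\hgt|b_a'|<\hgt|b_a|$
for $a=1,2$.
\end{enumerate}
\end{thm}

Comparing constant terms of norms in (2) shows that these $P_{\bb',\bb}$ lie in
$q^{-1}\cO$.

\subsection{Convex orders and semistable elements}

\begin{definition}
A \emph{slope system} is a family $(\Lambda_t)_{t\in T}$ of disjoint,
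additively closed subsets of $\N\I\setminus\{0\}$, with $T$ totally ordered,
subject to the following condition. For all $t\in T$ and $N\in\N$ there is a
linear form $\varphi\colon\Z\I\to\R$ which is positive, zero or negative on the
elements of $\Lambda_s$ of height $\le N$, according as $s>t$, $s=t$ or $s<t$.
We say that $\varphi$ \emph{separates at $t$}, and always take $N$ at least as
large as the heights under discussion.
\end{definition}

We use two kinds of slope systems. A linear form $\varphi$ gives a
\emph{linear} system, with $T=\R$ and $\Lambda_t$ the set of $\nu$ of slope
$\varphi(\nu)/\hgt\nu=t$. A \emph{convex order} is a total order on the set $T$
of rays $\R_{>0}\beta$, $\beta\in\Phi^+$, for which the sets
$\Lambda_t=t\cap\N\I$ form a slope system; compare \cite{TW16}. Convex orders
exist, as one may order the rays by a generic slope. In finite type, the order
attached to any reduced expression of $w_0$ is convex in this sense. Indeed,
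separating forms are found on the walls crossed by the corresponding gallery.

Call $\alpha$ a \emph{prefix} of $x\in\f_\nu$ if
$r_{\alpha,\nu-\alpha}(x)\ne0$. A prefix of $xy$ is the sum of a prefix of $x$
and a prefix of $y$. For $\nu\in\Lambda_t$, let $S_\nu\subseteq\f_\nu$ be the
space of \emph{semistable} elements, those whose nonzero prefixes are all sums
of elements of $\bigcup_{s\le t}\Lambda_s$. Then
$S(t)=\Q(q)\oplus\bigoplus_{\nu\in\Lambda_t}S_\nu$ is a subalgebra of $\f$.

A \emph{type} is a sequence $\tau=(\nu_1,\dots,\nu_k)$ with
$\nu_a\in\Lambda_{t_a}$ and $t_1>\dots>t_k$. It has length $k$ and weight
$\sum\nu_a$. Set $S_\tau=S_{\nu_1}\cdots S_{\nu_k}$. Put $\tau(t_a)=\nu_a$, and
$\tau(t)=0$ for all other $t$. For distinct types of equal weight, write
$\sigma<\tau$ if $\tau(t)-\sigma(t)\in\N\I$ at the largest $t$ where they
differ. This is a partial order.

\begin{lem}\label{lem:mackey}
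Let $\tau=(\nu_1,\dots,\nu_k)$ and $\sigma$ be types of equal weight, and let
$x=x_1\cdots x_k$ with $x_a\in S_{\nu_a}$. Then $r_\sigma(x)=0$ unless
$\sigma\le\tau$, and $r_\tau(x)=x_1\otimes\dots\otimes x_k$. Consequently the
spaces $S_\tau$ are mutually orthogonal, and multiplication
$S_{\nu_1}\otimes\dots\otimes S_{\nu_k}\to S_\tau$ is an isometric isomorphism.
\end{lem}

\begin{proof}
Let $t$ be the largest index occurring in $\sigma$ or $\tau$, and let $\varphi$
separate at $t$. Write $x=x'x''$, where $x'=x_1$ if $t_1=t$ and $x'=1$
otherwise. Then $\varphi\le0$ on the prefixes of $x'$, and $\varphi<0$ on the
nonzero prefixes of $x''$. Since $\varphi(\sigma(t))=0$, the elements $r(x)$
and $r(x')(1\otimes x'')$ have the same component in
$\f_{\sigma(t)}\otimes\f$. It vanishes unless $\tau(t)-\sigma(t)\in\N\I$, and
it is $x'\otimes x''$ if $\tau(t)=\sigma(t)$. The first assertion follows by
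induction. Finally, $(S_\sigma,S_\tau)\neq0$ forces both $\sigma\le\tau$ and
$\tau\le\sigma$.
\end{proof}

\begin{prop}\label{prop:HN}
For a linear system or a convex order, we have $\f=\bigoplus_\tau S_\tau$ and
\begin{equation}\label{eq:chS}
\ch S(t)=\prod_{\beta\in\Phi^+\cap\Lambda_t}(1-z^\beta)^{-\mult\beta}.
\end{equation}
Moreover, if $\nu\in\Lambda_t$ and $\varphi$ separates at $t$, then
$x\in\f_\nu$ is semistable if and only if $\varphi\le0$ on its prefixes.
\end{prop}

\begin{proof}
Consider first a linear system, where the last assertion is clear. Let
$0\ne x\in\f_\nu$ with $\nu\neq 0$. Among the nonzero prefixes of $x$ of
maximal slope, choose $\nu_1$ of maximal height. By coassociativity,
$r_{\nu_1,\nu-\nu_1}(x)\in S_{\nu_1}\otimes\f$. By anisotropy there is
$x_1\in S_{\nu_1}$ such that the element $x'$ defined by $(x',y)=(x,x_1y)$ is
nonzero. If $\gamma\ne0$ is a prefix of $x'$, then $\nu_1+\gamma$ is a prefix
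of $x$, so $\gamma$ has smaller slope than $\nu_1$. Repeating with $x'$, we
find a type $\tau$ with $(x,S_\tau)\ne0$. Hence $\f=\bigoplus S_\tau$, and
$\ch\f=\prod_t\ch S(t)$. The series $\log\ch S(t)$ is supported on $\Lambda_t$,
so \eqref{eq:chS} follows by taking the logarithm of \eqref{eq:ch}.

Now consider a convex order. Let $\nu\in\Lambda_t$, let $\varphi$ separate at
$t$, and write $S^\varphi$ for the spaces of the linear system of $\varphi$.
Clearly $S_\nu\subseteq S^\varphi_\nu$. Conversely, let $\alpha\ne0$ be a
prefix of $x\in S^\varphi_\nu$. By the linear case,
$(x,S^\varphi_\tau\f_{\nu-\alpha})\ne0$ for some $\varphi$-type $\tau$ of
weight $\alpha$. The first entry of $\tau$ is a prefix of $x$, so all entries
have slope $\le0$. By \eqref{eq:chS} for the linear system, $\alpha$ is a sum
of positive roots on which $\varphi\le0$. These lie on rays $\le t$. Thus
$S_\nu=S^\varphi_\nu$, which is the last assertion. It implies \eqref{eq:chS},
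because the positive roots of height $\le\hgt\nu$ killed by $\varphi$ are
exactly those on $t$. Now $\f=\bigoplus S_\tau$ by Lemma~\ref{lem:mackey} and
\eqref{eq:ch}.
\end{proof}

From now on we fix a convex order.

\subsection{Root vectors}

\begin{thm}\label{thm:PBWf}
There is a totally ordered family of root vectors $x_l\in S_{\beta_l}$, with
exactly $\mult\beta$ members of weight $\beta$ for each $\beta\in\Phi^+$, such
that the decreasingly ordered monomials $x_{\mathbf m}=\prod_lx_l^{m_l}$ form
an orthogonal basis of $\f$. The order refines the convex order, and
\begin{equation}\label{eq:norm}
(x_{\mathbf m},x_{\mathbf m})=\prod_l\Big((x_l,x_l)^{m_l}
\prod_{s=1}^{m_l}\big(1+q^{\beta_l\cdot\beta_l}+\dots
+q^{(s-1)\beta_l\cdot\beta_l}\big)\Big).
\end{equation}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:mackey} and Proposition~\ref{prop:HN}, it suffices to treat a
single algebra $S=S(t)$. Let $r^t$ be the sum of the components
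$r_{\alpha,\beta}$ with $\alpha,\beta\in\Lambda_t\cup\{0\}$. Coassociativity
and the last assertion of Proposition~\ref{prop:HN} give
$r^t(S)\subseteq S\otimes S$. If two prefixes of elements of $S$ have their sum
in $\Lambda_t$, a separating form shows that both lie in $\Lambda_t\cup\{0\}$.
Hence $r^t$ is multiplicative on $S$.

Let $S_+$ be the augmentation ideal. As in \cite{SV01}, choose a homogeneous
orthogonal basis $\{p_c\}$ of the orthogonal complement of $S_+^2$ in $S_+$.
These elements generate $S$, and $r^t(p_c)=p_c\otimes1+1\otimes p_c$. Order the
letters $c$ totally, and order words lexicographically. For a word
$u=c_1\cdots c_n$ put $p_u=p_{c_1}\cdots p_{c_n}$. For $y_1,\dots,y_k\in S$ we
obtain
\begin{equation}\label{eq:shuffle}
(y_1\cdots y_k,p_u)=\sum q^{d}\,(y_1,p_{u_1})\cdots(y_k,p_{u_k}).
\end{equation}
The sum is over all ways of distributing the positions of $u$ among subwords
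$u_1,\dots,u_k$. The exponent $d$ is the sum of $|p_{c_a}|\cdot|p_{c_b}|$ over
the positions $a<b$ such that $a$ goes to a later subword than $b$. In
particular $(p_w,p_u)=0$ unless $u$ is a rearrangement of $w$.

Let $V_w$ be the span of the $p_u$ with $u>w$ a rearrangement of $w$. Let $x_w$
be the unique element of $p_w+V_w$ orthogonal to $V_w$. The nonzero $x_w$ form
an orthogonal basis of $S$, and $(x_w,p_u)\ne0$ only if $u\le w$ is a
rearrangement of $w$.

Write $w=l_1\cdots l_k$ with $l_1\ge\dots\ge l_k$ Lyndon words, and let $m_l$
be the multiplicity of $l$ among these factors. By
\cite[Theorem 6.1]{Reu93}, $w$ is the largest shuffle of $l_1,\dots,l_k$. It
arises from exactly $\prod m_l!$ shuffles, which are therefore the permutations
of equal factors. We claim that
\[
x_w=x_{l_1}\cdots x_{l_k}.
\]
The right side lies in $p_w+V_w$. Suppose that it pairs nontrivially with
$p_u$. By \eqref{eq:shuffle}, $u$ is a shuffle of rearrangements $u_a\le l_a$.
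If $u'$ is the same shuffle of the $l_a$, then $u\le u'\le w$. This proves the
claim.

When $u=w$, we must have $u_a=l_a$ for all $a$. So only the permutations of
equal factors contribute to $(x_w,x_w)=(x_w,p_w)$, and this gives
\eqref{eq:norm}. In particular $x_w\ne0$ if and only if all $x_{l_a}\ne0$. Take
as root vectors the nonzero $x_l$ with $l$ Lyndon. Their number in each weight
is determined by \eqref{eq:chS}.
\end{proof}

\subsection{Standard basis for $\f$}

Let $\pi_\tau$ be the orthogonal projection onto $S_\tau$. For
$\nu\in\Lambda_t$, let $\B^{ss}_\nu$ be the set of $c\in\B\cap\f_\nu$ for which
$e_c:=\pi_\nu(c)$ is nonzero. A \emph{semistable sequence} of type
$(\nu_1,\dots,\nu_k)$ is a sequence $\bc=(c_1,\dots,c_k)$ with
$c_a\in\B^{ss}_{\nu_a}$. Put $e_\bc=e_{c_1}\cdots e_{c_k}$.

\begin{thm}\label{thm:std}
\leavevmode
\begin{enumerate}
\item The $e_\bc$ with $\bc$ of type $\tau$ form an $\A$-basis of
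$S_\tau\cap\fA$.
\item There are a bijection $b\mapsto\bc(b)$ from $\B$ to the set of semistable
sequences, and signs $\epsilon_b$, such that the elements
$e_b:=\epsilon_be_{\bc(b)}$ satisfy
\[
b=e_b+\sum_{\tau(b')>\tau(b)}R_{b',b}\,e_{b'},
\qquad R_{b',b}\in q^{-1}\Z[q^{-1}].
\]
Here $\tau(b)$ is the type of $\bc(b)$.
\item For $x\in\f$ and $\bc$ of type $\tau$, the coefficient of $e_\bc$ in $x$
is the coefficient of $c_1\otimes\dots\otimes c_k$ in $r_\tau(x)$. In symmetric
type, $\epsilon_b=1$ and $R_{b',b}\in\N[q^{-1}]$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $m$ denote multiplication. By the isometry in Lemma~\ref{lem:mackey},
\begin{equation}\label{eq:proj}
\pi_\tau=m\circ(\pi_{\nu_1}\otimes\dots\otimes\pi_{\nu_k})\circ r_\tau .
\end{equation}
Each weight has at most one type of length one, and $\sum_\tau\pi_\tau=1$. By
induction on height, all $\pi_\tau$ therefore preserve $\fA$.

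We prove (1) and (2) in weight $\nu\neq0$ by induction on $\hgt\nu$. Let $J$ be
the sum of the $S_\tau$ of weight $\nu$ and length $\ge2$. If
$\nu\in\Lambda_t$, a separating form shows that each such $\tau$ has $t_1>t$,
whence $\tau>(\nu)$. For these $\tau$, statement (1) follows from
\eqref{eq:proj} and the induction hypothesis. The resulting $e_\bc$ form an
$\A$-basis of $J\cap\fA$. It is almost orthonormal by Lemma~\ref{lem:mackey}
and induction.

For $\bc$ of type $\tau$, Lemma~\ref{lem:mackey} also gives
\[
c_1\cdots c_k\in e_\bc+\sum_{\sigma>\tau}S_\sigma .
\]
The left side is integral and bar-invariant. Hence the bar involution preserves
$J\cap\fA$ and is unitriangular in the basis $\{e_\bc\}$. By
\cite[24.2.1]{Lu93} there are bar-invariant elements
$C_\bc\in e_\bc+\sum q^{-1}\Z[q^{-1}]e_{\bc'}$, the sum being over $\bc'$ of
larger type. Their norms lie in $1+q^{-1}\cO$, so $C_\bc\in\pm\B$. Thus $J$ is
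spanned by a subset of $\B$, and (2) holds for this subset.

If $\nu$ lies in no $\Lambda_t$, then $J=\f_\nu$ and we are done. Otherwise
$J=S_\nu^\perp$, the remaining elements of $\B\cap\f_\nu$ form $\B^{ss}_\nu$,
and (1) follows for $\tau=(\nu)$. For $b\in\B^{ss}_\nu$, put $\bc(b)=(b)$ and
$\epsilon_b=1$. Write $b=e_b+\sum a_\bc e_\bc$ with $e_\bc\in J$ and
$a_\bc\in\A$. Each such $e_\bc$ is a $\Z[q^{-1}]$-combination of elements of
$\B\setminus\{b\}$, so $(b,e_\bc)\in q^{-1}\cO$. The Gram matrix of the $e_\bc$
is invertible over $\cO$. Hence $a_\bc\in q^{-1}\Z[q^{-1}]$, which completes
(2).

The first sentence of (3) is \eqref{eq:proj}. In symmetric type, $r_\tau(b)$
has coefficients in $\N[q,q^{-1}]$ \cite[14.4.13]{Lu93}, and the second
sentence follows. This last step is the idea of Oya \cite{Oy18} in finite type.
\end{proof}

Choose a total order on each $\B^{ss}_\nu$, and let $\{e_c^\circ\}$ be the
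Gram--Schmidt orthogonalization of $\{e_c\}$, without normalization. For
$\bc(b)=(c_1,\dots,c_k)$ put
$e_b^\circ=\epsilon_be^\circ_{c_1}\cdots e^\circ_{c_k}$.

\begin{cor}\label{cor:GS}
The basis $\{e_b^\circ\}$ of $\f$ is orthogonal. The expansion of $\B$ in it is
unitriangular, with off-diagonal entries in $q^{-1}\cO$.
\end{cor}

\begin{proof}
The $e_c$ are almost orthonormal, and $1+q^{-1}\cO$ consists of units of $\cO$.
So the Gram--Schmidt coefficients lie in $q^{-1}\cO$. Now use
Lemma~\ref{lem:mackey} and Theorem~\ref{thm:std}.
\end{proof}

\begin{rem}\label{rem:finite}
In finite type, Lusztig's root vectors are semistable for the order given by
the reduced expression; see \cite[Theorem 3.1]{Mc15}, with conventions as in
\cite{BKM14}. Each nonzero $S_\tau$ is then the line through one element of
Lusztig's PBW basis. That element is congruent modulo $q^{-1}$ to some
$b\in\B$, so it equals $e_b=e_b^\circ$, and $\epsilon_b=1$. We have not
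determined the signs $\epsilon_b$ for general nonsymmetric data. They are part
of the definition of $e_b$, and no statement below depends on their values.
\end{rem}

\section{Canonical basis via indecomposable 1-morphisms}
\label{sec:cat}

In this section the Cartan datum is symmetric. We identify $\Bdot$ with the
basis of indecomposable 1-morphisms, and then describe $\mathcal F_\zeta^{-1}$
by diagrams.

\subsection{The Kac--Moody 2-category}

We work over $\C$ with the geometric parameters
$Q_{ij}(u,v)=(v-u)^{n_{ij}}(u-v)^{n_{ji}}$ for $i\ne j$, where $n_{ij}\in\N$
and $n_{ij}+n_{ji}=-i\cdot j$. Let $\cH$ be the monoidal KLR category and $\fU$
the Kac--Moody 2-category \cite{KL09,KL10,R08,Br16}. Both are completed under
grading shifts, finite direct sums and summands. We write $\fU\one_\zeta$ for
the category of 1-morphisms with source $\zeta$. A \emph{word} is a composite
of the generating 1-morphisms $\sE_i,\sF_i$. The symbol $\Hom$ includes
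morphisms of all degrees, and $\dim_qV=\sum_d(\dim V_d)q^{-d}$. We use the
following known results.

\begin{enumerate}
\item[(U1)] \cite{KL09,VV11,R12} We have $K_0(\cH)=\fA$. Up to shift, the
indecomposable objects are objects $\sP_b$ of class $b\in\B$. Upward and
downward strands define functors $\sM\mapsto\sM^\pm\one_\zeta$ from $\cH$ to
$\fU\one_\zeta$, which lift $x\mapsto x^\pm\one_\zeta$.

\item[(U2)] \cite{KL10,Br16} The 1-morphisms $\sE_i$ and $\sF_i$ are biadjoint
up to shift. The unit $\one_\mu\to\sE_i\sF_i\one_\mu$ and the counit
$\sE_i\sF_i\one_\mu\to\one_\mu$ have degree $1-\langle i,\mu\rangle$. For
$i\ne j$ we have $\sE_i\sF_j\cong\sF_j\sE_i$.

\item[(U3)] (Nondegeneracy, formulated in \cite{KL10} and proved in
\cite{We16}; see also \cite{BWW25}.) Let $\sM,\sN$ be words. For each matching
of their letters that respects colors and orientations, choose a diagram in
which no strand crosses itself and no two strands cross twice. Mark a point on
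each strand. These diagrams, with arbitrary numbers of dots at the marked
points, form a basis of $\Hom(\sM,\sN)$ over $\Pi$. Here $\Pi$ is the
polynomial algebra of bubbles, with one generator of each degree $2,4,\dots$
for each color. We put the bubbles in the leftmost region, as we may by
rotating diagrams.

\item[(U4)] (\cite{KL10}, given (U3).) The categories $\fU\one_\zeta$ are
Krull--Schmidt, and $K_0(\fU)={}_\A\Udot$. In particular, 1-morphisms with the
same class are isomorphic. A contravariant duality $\D$ fixes all words and
induces the bar involution. Moreover,
\begin{equation}\label{eq:hom}
\dim_q\Hom(\sM,\sN)=\big(\overline{[\sM]},[\sN]\big)\dim_q\Pi .
\end{equation}
\end{enumerate}

Call a graded algebra \emph{connected} if it is zero in negative degrees and is
$\C$ in degree zero. By \eqref{eq:hom}, $\End(\sP_b^\pm\one_\zeta)$ is
connected for all $b\in\B$.

\subsection{Adding a vertex}

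Fix $\zeta\in X$ and an integer $n>\max_i|\langle i,\zeta\rangle|$. Extend the
Cartan datum to the symmetric datum on $\I\sqcup\{\infty\}$ with
\[
i\cdot\infty=-n-\langle i,\zeta\rangle\qquad(i\in\I).
\]
Choose for it a regular root datum containing fundamental weights, and
geometric parameters extending the given ones. Let $\tU$ be the resulting
2-category. Choose a weight $\kappa$ with $\langle i,\kappa\rangle=-n$ for all
$i\in\I$. The target of $\sF_\infty\one_\kappa$ then pairs with each $i\in\I$
as $\zeta$ does. The relations among diagrams colored by $\I$ depend only on
these pairings, so we have a functor
\[
\Psi\colon\fU\one_\zeta\longrightarrow\tU\one_\kappa,
\qquad \sM\mapsto\sM\sF_\infty\one_\kappa .
\]
In applying (U3) to images of words, we may draw the unique $\infty$-strand
vertically at the far right. This gives an isomorphism, compatible with
composition,
\begin{equation}\label{eq:Z}
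\Hom(\Psi\sM,\Psi\sN)\cong\Hom(\sM,\sN)\otimes Z .
\end{equation}
Here $Z$ is the connected polynomial algebra generated by the dot on that
strand and the $\infty$-bubbles. The degree zero part of
$\End(\sM)\otimes Z_{>0}$ is nilpotent, since the grading of $\End(\sM)$ is
bounded below. Hence $\Psi$ preserves indecomposability. Reducing modulo
$Z_{>0}$ shows that $\Psi\sM\cong\Psi\sN$ implies $\sM\cong\sN$.

Let $\cC$ be the quotient of $\tU\one_\kappa$ by the ideal spanned by the
morphisms that factor through some $\sN\sF_i\one_\kappa$, where $i\in\I$ and
$\sN$ is any 1-morphism of $\tU$. The left action of $\tU$ and the duality $\D$
descend to $\cC$. As a quotient of a Krull--Schmidt category, $\cC$ is
Krull--Schmidt. Its indecomposables are the nonzero images of indecomposables,
and two of these are isomorphic in $\cC$ only if they were isomorphic in
$\tU\one_\kappa$.

\begin{lem}\label{lem:degree}
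Let $\sM\in\fU\one_\zeta$. For $n$ sufficiently large, the map
$\End(\sM)\to\End_\cC(\Psi\sM)$ is injective in degrees $\le0$.
\end{lem}

\begin{proof}
Put $\sY=\Psi\sM$. Let $f\colon\sY\to\sN\sF_i$ and $g\colon\sN\sF_i\to\sY$ be
homogeneous, with $i\in\I$. Let $\eta\colon\one_\kappa\to\sE_i\sF_i\one_\kappa$
and $\varepsilon\colon\sE_i\sF_i\one_\kappa\to\one_\kappa$ be the unit and
counit in (U2). Both have degree $n+1$. By the two adjunctions, there are
$f'\colon\sY\sE_i\to\sN$ and $g'\colon\sN\to\sY\sE_i$ with
$f=(f'\sF_i)\circ(\sY\eta)$ and $g=(\sY\varepsilon)\circ(g'\sF_i)$. Thus
\[
g\circ f=(\sY\varepsilon)\circ\big((g'\circ f')\sF_i\big)\circ(\sY\eta).
\]
Now $\sY\sE_i\cong\sM\sE_i\sF_\infty\one_{\kappa-i}$. As in \eqref{eq:Z}, its
endomorphism algebra is $\End_\fU(\sM\sE_i\one_{\zeta-i})\otimes Z$. This
vanishes in degrees below $-d$, for some $d$ independent of $n$, $\sN$ and $i$.
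So a nonzero $g\circ f$ has degree at least $2(n+1)-d$, which is positive for
large $n$. Together with \eqref{eq:Z}, this proves the lemma.
\end{proof}

\subsection{Extremal objects}

Let $\U_\I$ be the subalgebra of the enlarged quantum group generated by its
Cartan part and the $E_i,F_i$ for $i\in\I$, and let $W$ be its Weyl group. Let
$V\subseteq\Q(q)\otimes_\A K_0(\cC)$ be the $\U_\I$-submodule generated by
$[\one_\kappa]$. For $i\in\I$, the class $[\one_\kappa]$ is killed by $F_i$. It
is also killed by $E_i^{(n+1)}$, since (U4) gives
\[
\sE_i^{(n+2)}\sF_i\one_\kappa\cong
\sF_i\sE_i^{(n+2)}\one_\kappa\oplus\sE_i^{(n+1)}\one_\kappa .
\]
So $V$ is a quotient of the simple integrable module of lowest weight $\kappa$.

We define \emph{extremal objects} recursively. The object $\one_\kappa$ is
extremal. If $\sX$ is extremal with target $\mu$, and
$a=-\langle i,\mu\rangle>0$ for some $i\in\I$, then $\sE_i^{(a)}\sX$ is
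extremal. The target $\mu$ of an extremal object $\sX$ lies in $W\kappa$. An
object of $\cC$ with class zero is zero. Hence, for $i\in\I$, we have in $\cC$
\begin{equation}\label{eq:ext}
\sE_i\sX=0\ \text{ if }\langle i,\mu\rangle\ge0,
\qquad
\sF_i\sX=0\ \text{ if }\langle i,\mu\rangle\le0 .
\end{equation}

\begin{lem}\label{lem:demazure}
Let $\bi$ be a sequence in $\I$. Up to shift, each indecomposable summand of
$\sE_\bi\one_\kappa$ in $\cC$ is a summand of $\sF_{\mathbf k}\sX$ for some
sequence $\mathbf k$ in $\I$ and some extremal object $\sX$.
\end{lem}

\begin{proof}
Let $\sX$ be extremal with target $\mu$, and put $a=-\langle i,\mu\rangle$. By
\eqref{eq:ext}, $E_i[\sX]$ is zero if $a\le0$, and is
$F_i^{(a-1)}[\sE_i^{(a)}\sX]$ if $a>0$. So $\sum_\sX\U_\I^-[\sX]$ is stable
under all $E_i$ with $i\in\I$, and equals $V$. Thus $[\sE_\bi\one_\kappa]$ is a
$\Q(q)$-combination of classes $[\sF_{\mathbf k}\sX]$. The lemma follows, since
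the indecomposables up to shift give a basis of $K_0(\cC)$.
\end{proof}

The next lemma is the key step.

\begin{lem}\label{lem:full}
If $\sX$ is extremal with target $\mu$, then the functor $\tU\one_\mu\to\cC$,
$\sN\mapsto\sN\sX$, is full.
\end{lem}

\begin{proof}
This is clear for $\sX=\one_\kappa$. Suppose that it holds for $\sX'$ with
target $\mu'$. Let $\sX=\sG\sX'$, where $\sG=\sE_i^{(a)}\one_{\mu'}$ and
$a=-\langle i,\mu'\rangle>0$. The iterated counit
$\sE_i^a\sF_i^a\one_\mu\to\one_\mu$ has degree $\sum_{s=1}^a(1+a-2s)=0$. So
$\sG^*=\sF_i^{(a)}\one_\mu$ is right adjoint to $\sG$, with a unit
$\eta\colon\one_{\mu'}\to\sG^*\sG$ of degree zero.

Since $\langle i,\mu\rangle=a$, \cite[23.1.3]{Lu93} and (U4) show that
$\sG\sG^*$ is the direct sum of $\one_\mu$ and of shifts of
$\sF_i^{(s)}\sE_i^{(s)}\one_\mu$ with $s\ge1$. Let
$\iota\colon\one_\mu\to\sG\sG^*$ and $p\colon\sG\sG^*\to\one_\mu$ be the
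inclusion and the projection. The other summands annihilate $\sX$ by
\eqref{eq:ext}. Therefore $(\iota\circ p)\sX$ is the identity of $\sG\sG^*\sX$
in $\cC$.

By assumption, any morphism $\sN\sX\to\sN'\sX$ in $\cC$ has the form $f\sX'$
with $f\colon\sN\sG\to\sN'\sG$. By adjunction, $f=(h\sG)\circ(\sN\sG\eta)$ for
some $h\colon\sN\sG\sG^*\to\sN'$. Inserting $\sN(\iota\circ p)\sX$, we obtain
in $\cC$
\[
f\sX'=\big((h\circ\sN\iota)\sX\big)\circ(\sN c\,\sX'),
\qquad c=(p\sG)\circ(\sG\eta)\in\End(\sG).
\]
The morphism $c$ has degree zero and $\End(\sG)$ is connected, so $c$ is a
scalar. Hence $f\sX'$ is the image of a scalar multiple of
$h\circ\sN\iota\colon\sN\to\sN'$.
\end{proof}

\subsection{Indecomposables vs canonical basis}

\begin{thm}\label{thm:indec}
Let the Cartan datum be symmetric. Every indecomposable 1-morphism of $\fU$ has
a self-dual shift, and the classes of the self-dual indecomposable 1-morphisms
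are exactly the elements of $\Bdot$.
\end{thm}

\begin{proof}
Let $\sP\in\fU\one_\zeta$ be indecomposable. The elements
$F_\bj E_\bi\one_\zeta$ span $\Udot\one_\zeta$, so up to shift $\sP$ is a
summand of a word $\sF_\bj\sE_\bi\one_\zeta$. Choose $n$ as in
Lemma~\ref{lem:degree} for $\sP$. Then $\Psi\sP$ is nonzero in $\cC$, hence
indecomposable there. Up to shift it is a summand of
\[
\sF_\bj\sE_\bi\sF_\infty\one_\kappa\cong\sF_\bj\sF_\infty\sE_\bi\one_\kappa ,
\]
and so, by Lemma~\ref{lem:demazure}, of some
$\sF_\bj\sF_\infty\sF_{\mathbf k}\sX$ with $\sX$ extremal. Decompose
$\sF_\bj\sF_\infty\sF_{\mathbf k}$ by (U1) for the enlarged datum. After
shifting $\sP$, we find that $\Psi\sP$ is a summand in $\cC$ of
$\sY=\sP_{\tilde b}^-\sX$, where $\tilde b$ is a canonical basis element of the
enlarged algebra $\f$.

Let $\mu$ be the target of $\sX$. By Lemma~\ref{lem:full}, $\End_\cC(\sY)$ is a
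quotient of the connected algebra $\End(\sP_{\tilde b}^-\one_\mu)$. Therefore
$\Psi\sP\cong\sY$ in $\cC$, and $\End(\sP)$ is connected by
Lemma~\ref{lem:degree}.

The class of $\sY$ in $K_0(\tU)$ is bar-invariant, so $\D\sY\cong\sY$. Also
$\Psi\D\sP\cong\D\Psi\sP$, as the classes agree. Hence the indecomposables
$\Psi\D\sP$ and $\Psi\sP$ are isomorphic and nonzero in $\cC$. They are then
isomorphic in $\tU\one_\kappa$, and $\D\sP\cong\sP$.

Thus $[\sP]$ is bar-invariant, and $([\sP],[\sP])\in1+q^{-1}\cO$ by
\eqref{eq:hom}. So $[\sP]\in\pm\Bdot$. The self-dual indecomposables give a
basis of $K_0(\fU)$, which therefore agrees with $\Bdot$ up to signs. Finally,
$b_1^+b_2^-\one_\zeta$ is the class of the 1-morphism
$\sP_{b_1}^+\sP_{b_2}^-\one_\zeta$, and by Theorem~\ref{thm:wang} it contains
$b_1\dia b_2$ with coefficient $1$. Hence all the signs are positive.
\end{proof}

We write $\sP_\zeta(\bb)$ for the indecomposable of class $b_1\dia b_2$.

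\begin{cor}
Let $\fU$ act on a graded Krull--Schmidt category. Then each element of $\Bdot$
sends the class of any object to an $\N[q,q^{-1}]$-combination of classes of
indecomposables. \qed
\end{cor}

For the action of $\fU$ on itself, this recovers the positivity of
multiplication proved in \cite{FH26b}.

\subsection{Proper standard modules}

By a \emph{module} we mean a graded linear functor $V$ from $\fU\one_\zeta$ to
graded vector spaces. Let $L_\zeta(\bb)$ be the simple module whose value on
$\sP_\zeta(\bb)$ is $\C$. Its graded composition multiplicity in $V$ is
\[
[V:L_\zeta(\bb)]_q=\dim_qV(\sP_\zeta(\bb)).
\]
Let $H_\alpha$ be the KLR algebra of weight $\alpha$, with idempotents $1_\bi$.
A finite-dimensional graded $H_\alpha$-module $L$ defines a linear form
$\chi_L$ on $\f$, supported in weight $\alpha$, by
$\chi_L(\theta_\bi)=\dim_q1_\bi L$. By (U1), the simple modules $L_b$, suitably
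shifted, give the basis dual to $\B$. We use the same notation for
$H_\alpha\otimes H_\beta$ and $\f\otimes\f$.

Call the words $\sE_\bi\sF_\bj\one_\zeta$ \emph{sorted}. Their classes span
$\Udot\one_\zeta$, so every indecomposable is, up to shift, a summand of one of
them. Let $\sG_{\alpha,\beta}$ be the direct sum of the sorted words with $\bi$
of weight $\alpha$ and $\bj$ of weight $\beta$. Let
$\Theta_{\alpha,\beta}(\sM)$ be the quotient of $\Hom(\sG_{\alpha,\beta},\sM)$
by the multiples of $\Pi_{>0}$ and by the morphisms factoring through sorted
words of length less than $\hgt(\alpha+\beta)$. For a finite-dimensional graded
$H_\alpha\otimes H_\beta$-module $L$, we define, following \cite{Br23}, the
module
\[
\bar\Delta_\zeta(L)=\Theta_{\alpha,\beta}(-)\otimes_{H_\alpha\otimes H_\beta}L .
\]

\begin{prop}\label{prop:Gamma}
For $\sM\in\fU\one_\zeta$ we have
$\dim_q\bar\Delta_\zeta(L)(\sM)=\chi_L\big(\mathcal F_\zeta^{-1}[\sM]\big)$.
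\end{prop}

\begin{proof}
Let $\sM$ be a sorted word. Consider the matchings from sorted words to $\sM$
which have no caps and preserve the order of the through strands. Fix a diagram
for each as in (U3). A \emph{cup diagram}
$d\colon\sE_{\bi(d)}\sF_{\bj(d)}\one_\zeta\to\sM$ is one of these, with any
numbers of dots at the marked points of its cups. Let $d^\dagger$ be its mirror
image, a morphism of the same degree in the opposite direction.

By (U3), for sorted words $\sM',\sM$ the composites $d\circ h\circ d'^\dagger$
form a $\Pi$-basis of $\Hom(\sM',\sM)$. Here $d$ and $d'$ run over the cup
diagrams of $\sM$ and $\sM'$, and $h$ runs over the usual diagram basis of
$1_{\bi(d)}H_\alpha1_{\bi(d')}\otimes1_{\bj(d)}H_\beta1_{\bj(d')}$.

We claim that a morphism factoring through a sorted word of length $m$ lies in
the $\Pi$-span of the basis elements with at most $m$ through strands. Indeed,
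expand both factors in the basis. Terms in which a factor has fewer than $m$
through strands are covered by induction on $m$. The others have the form
$d\circ hh'\circ d'^\dagger$, and we expand $hh'$ in $H_\alpha\otimes H_\beta$.

By the claim, $\Theta_{\alpha,\beta}(\sM)$ is the direct sum of the right
modules $1_{\bi(d)}H_\alpha\otimes1_{\bj(d)}H_\beta$, generated in degree
$\deg d$. Hence
\begin{equation}\label{eq:Gamma}
\dim_q\bar\Delta_\zeta(L)(\sM)=\chi_L(\Gamma[\sM]),
\qquad
\Gamma[\sM]:=\sum_dq^{-\deg d}\,\theta_{\bi(d)}\otimes\theta_{\bj(d)} .
\end{equation}
The sums over dots are geometric series, so $\Gamma[\sM]\in\f\otimes\f$. The
left side of \eqref{eq:Gamma} defines an $\A$-linear function on
$K_0(\fU\one_\zeta)$, and the $\chi_L$ separate the points of $\f\otimes\f$.
So $\Gamma$ extends to a linear map $\Udot\one_\zeta\to\f\otimes\f$, and the
first equality in \eqref{eq:Gamma} holds for every object $\sM$.

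It remains to show that $g=\Gamma\mathcal F_\zeta$ is the identity. We have
$(\theta_\bi,\theta_{\bi'})=\dim_q1_\bi H_\alpha1_{\bi'}$ \cite{KL09}. Counting
the basis elements $d\circ h\circ d'^\dagger$ and using \eqref{eq:hom}, we see
that $\Gamma$ is an isometry. Hence so is $g$. By \eqref{eq:Gamma} and
Theorem~\ref{thm:wang}(1), $g-1$ lowers the total height. If $g\ne1$, there is
therefore a $y$ such that $z=gy-y$ is nonzero and $gz=z$. Then
$(z,z)=(gy,gz)-(y,z)=0$, contradicting anisotropy.
\end{proof}

\section{PBW basis for $\Udot$ of arbitrary type}

We return to an arbitrary Cartan datum with a convex order. We assemble the
preceding results, and close with examples in affine type.

\subsection{PBW basis vs canonical basis}

In symmetric type, for $b\in\B$ with $\bc(b)=(c_1,\dots,c_k)$, let
$K_b=L_{c_1}\circ\dots\circ L_{c_k}$ be the induced module over the KLR
algebra.

\begin{thm}\label{thm:main}
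Let $\Udot$ be of any symmetrizable Kac--Moody type, and fix a convex order.
\begin{enumerate}
\item The elements $x_{\mathbf m}\fus x_{\mathbf n}$ form an orthogonal basis
of $\Udot$, the \emph{PBW basis}. The norm of
$x_{\mathbf m}\fus x_{\mathbf n}$ is the product of the norms \eqref{eq:norm}
for $\mathbf m$ and $\mathbf n$.

\item The elements $e_{b_1}\fus e_{b_2}$ form a basis of $\Udot$, the
\emph{standard basis}. Two of them are orthogonal unless they have the same
triple $(\zeta,\tau(b_1),\tau(b_2))$. The matrix $D$ defined by
\[
b_1\dia b_2=\sum_{\bb'}D_{\bb',\bb}\;e_{b_1'}\fus e_{b_2'}
\]
is unitriangular, with off-diagonal entries in $q^{-1}\Z[[q^{-1}]]\cap\Q(q)$.

\item The elements $e^\circ_{b_1}\fus e^\circ_{b_2}$ form an orthogonal basis
of $\Udot$. The expansion of $\Bdot$ in it is unitriangular, with off-diagonal
entries in $q^{-1}\Z[[q^{-1}]]\cap\Q(q)$.

\item If the Cartan datum is symmetric, then
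\[
P_{\bb',\bb}=\big[\bar\Delta_\zeta(L_{b_1'}\boxtimes L_{b_2'}):L_\zeta(\bb)\big]_q,
\qquad
D_{\bb',\bb}=\big[\bar\Delta_\zeta(K_{b_1'}\boxtimes K_{b_2'}):L_\zeta(\bb)\big]_q .
\]
In particular, these coefficients lie in $\N[[q^{-1}]]\cap\Q(q)$.
\end{enumerate}
In finite type, for the order given by a reduced expression of $w_0$, the bases
in {\rm(2)} and {\rm(3)} are Wang's PBW basis, and so is the basis in {\rm(1)}
up to scalars.
\end{thm}

\begin{proof}
The spaces $\Udot\one_\zeta$ are mutually orthogonal, and each
$\mathcal F_\zeta$ is an isometric isomorphism. So the statements on bases,
orthogonality and norms follow from Lemma~\ref{lem:mackey},
Theorems~\ref{thm:PBWf} and~\ref{thm:std}, and Corollary~\ref{cor:GS}. For
triangularity, substitute the expansion in Theorem~\ref{thm:std}(2) or
Corollary~\ref{cor:GS} into Theorem~\ref{thm:wang}(2). Here pairs $\bb$ are
ordered first by total height, and then by the product of the triangularity
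orders on $\B$.

We prove (4). By Theorem~\ref{thm:indec} and Proposition~\ref{prop:Gamma},
\[
\big[\bar\Delta_\zeta(L):L_\zeta(\bb)\big]_q
=\chi_L\big(\mathcal F_\zeta^{-1}(b_1\dia b_2)\big).
\]
The forms $\chi_{L_b}$ are dual to $\B$, which gives the first formula. The
shuffle formula for the character of an induced module \cite{KL09} reads
\[
\chi_{K_b}=(\chi_{L_{c_1}}\otimes\dots\otimes\chi_{L_{c_k}})\circ r_{\tau(b)} .
\]
By Theorem~\ref{thm:std}(3), the forms $\chi_{K_b}$ are thus dual to the basis
$\{e_b\}$. This gives the second formula.

The final assertion follows from Remark~\ref{rem:finite}.
\end{proof}

\subsection{Obstructions in affine type}

The isometry $x\mapsto x\fus1=x^+\one_\zeta$ carries $\B$ into $\Bdot$, and it
carries our three bases of $\f$ into those of Theorem~\ref{thm:main}. The
following proposition therefore shows that triangularity cannot be added to
part~(1) of that theorem. It also shows that orthogonality cannot be added to
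part~(2), nor positivity to part~(3).

\begin{prop}\label{prop:sharp}
Let the Cartan datum be affine, with minimal positive imaginary root $\delta$.
\begin{enumerate}
\item If $0\ne x\in S_\delta$, then no multiple of $x^2$ belongs to an
orthogonal basis of $\f_{2\delta}$ that is triangular with respect to $\B$.
\item In type $A_2^{(1)}$, the space $\f_\delta$ has no orthogonal basis in
which the expansion of $\B$ is unitriangular with coefficients in
$\N[[q^{-1}]]$.
\end{enumerate}
Both statements hold for every ordering of $\B$.
\end{prop}

\begin{proof}
(1) Up to scalars, such a basis arises from $\B$ by Gram--Schmidt
orthogonalization. So each of its norms has the form $f^2u$ with $f\in\Q(q)$
and $u\in1+q^{-1}\cO$, and its leading coefficient is a square in $\Q$. On the
other hand, $\delta$ is indivisible, so $r^t(x)=x\otimes1+1\otimes x$ for the
ray $t$ of $\delta$. As $\delta\cdot\delta=0$, we get $(x^2,x^2)=2(x,x)^2$. The
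leading coefficient of this is not a square, and neither is that of the norm of
any nonzero multiple of $x^2$.

(2) Put $s=q^{-1}$. Place the six monomials $\theta_i\theta_j\theta_k$ with
$\{i,j,k\}=\I$ on a hexagon, so that neighbors differ by an adjacent
transposition. Two monomials at distance $d$ pair to $s^d(1-s^2)^{-3}$. They
therefore lie in $\pm\B$, and by \cite[14.4.13]{Lu93} they form
$\B\cap\f_\delta$. Direct multiplication shows that the inverse of their Gram
matrix is proportional to the matrix with entries
\[
1+s^2,\qquad -s,\qquad -s^4,\qquad s^3+s^5
\]
at distances $0,1,2,3$ respectively.

Number the monomials $b_1,\dots,b_6$ in any way. Suppose that
$b_k=y_k+\sum_{j<k}a_{jk}y_j$ with the $y_j$ orthogonal. Then $y_6$ is
orthogonal to $b_1,\dots,b_5$, so its coordinates are proportional to a column
of the inverse Gram matrix. Its coordinates at $b_6$ and $b_5$ are $1$ and
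$-a_{56}$. According to the distance between $b_5$ and $b_6$, we find
\[
a_{56}=\frac{s}{1+s^2},\qquad \frac{s^4}{1+s^2},\qquad\text{or}\qquad -s^3 .
\]
None of these lies in $\N[[s]]$.
\end{proof}

\end{document}
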